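\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\de}{\partial}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\JJ}{\mathbb{J}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\kl}{\mathsf{l}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\wa}{\mathsf{a}}
\newcommand{\wb}{\mathsf{b}}
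\newcommand{\err}{\mathfrak{e}}
\newcommand{\tu}{\tilde u}
\newcommand{\tth}{\tilde\theta}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\bullpar}[1]{\medskip\noindent$\bullet$ \textbf{#1.}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Global inviscid damping in Boussinesq]{Global nonlinear inviscid damping in the two-dimensional Boussinesq equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Inviscid damping, stratified Couette flow, Richardson number, Gevrey regularity, Lagrangian displacement}

\begin{document}

\begin{abstract}
We consider Gevrey-$1/s$ perturbations of size $\eps$ of the stably stratified Couette flow in the two-dimensional inviscid Boussinesq equations. For Richardson number above $1/4$, Bedrossian, Bianchini, Coti Zelati and Dolce showed that such perturbations follow the linear dynamics up to times of order $\eps^{-2}$. We prove that if $s>3/4$ the linear rates persist \emph{for all time}. Velocity and density fluctuations decay like $t^{-1/2}$, even though the vorticity grows like $t^{1/2}$ and the density overturns. Global inviscid damping holds in fact for every positive Richardson number, provided $s$ exceeds an explicit threshold smaller than $1$. For the remaining $s>1/2$ we obtain a polynomial lifespan, which is much longer than $\eps^{-2}$ in the Miles--Howard regime. Both the threshold and the exponent of the lifespan are matched by a secondary instability of the equations linearized around small plane waves. The proof combines (A) an induction over dyadic time intervals, based on approximate solutions of very low frequency, with (B) a stability estimate for the Lagrangian displacement, in which the large velocity gradient does not appear.
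\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study an ideal, stably stratified fluid on $\TT\times\RR$, in the Boussinesq approximation, close to the Couette flow with an affine density profile. Write the velocity as $V=(y,0)+u$ and the normalized density as $\theta-y$. Then
\begin{equation}\label{eq:B}
\begin{cases}
\de_tu+V\cdot\nabla u+(u^y,0)+\nabla P=-\beta^2\theta e_2,\qquad \nabla\cdot u=0,\\
\de_t\theta+V\cdot\nabla\theta=u^y,
\end{cases}
\end{equation}
where $\beta^2>0$ is the Richardson number. In terms of the material derivative $D=\de_t+V\cdot\nabla$ and the vorticity $\omega=\curl u=\de_xu^y-\de_yu^x$, we have
\begin{equation}\label{eq:Bvort}
D\omega=-\beta^2\de_x\theta,\qquad D(\theta-y)=0.
\end{equation}

The linearized problem is well understood, through the work of Hartman \cite{Har}, Yang and Lin \cite{YL} and Bianchini, Coti Zelati and Dolce \cite{BCZD}; see \cite{CZN,EN} for later developments. The $x$-dependent parts of $u^x$ and $\theta$ decay like $t^{-\gamma_\beta}$, where
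\[
\gamma_\beta=\tfrac12-\re\sqrt{\tfrac14-\beta^2}\in\left(0,\tfrac12\right],
\]
while $\omega$ and $\nabla\theta$ grow like $t^{1-\gamma_\beta}$. There is a logarithmic correction at $\beta=1/2$. In the Miles--Howard regime $\beta>1/2$ \cite{Mil,How} one has $\gamma_\beta=1/2$.

For homogeneous fluids the vorticity stays bounded, and nonlinear inviscid damping holds for all time in Gevrey classes \cite{BM,IJ,MZ}; high regularity is needed \cite{DM}. For the stratified Couette flow, global results are available in the presence of dissipation, see for instance \cite{MSZ,ZZ}. For \eqref{eq:B} itself, the best result known to us is that of Bedrossian, Bianchini, Coti Zelati and Dolce \cite{BBCZD}. For $\beta>1/2$ and data of size $\eps$ in the Gevrey class $1/s$, $s>1/2$, they established the linear rates for $t\leq\delta^2\eps^{-2}$, with $\delta$ small. This is the time interval on which $\omega$ and $\nabla\theta$ remain small. They expected that afterwards the density overturns and a secondary instability drives the solution into a fully nonlinear regime. Zillinger \cite{Zil} studied a linearization around plane waves on the same time scale.

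\subsection{The main results}
We show that, for sufficiently regular data, the density does overturn but no transition takes place. The Miles--Howard condition is not needed for this stability. As in \cite{BBCZD}, let
\[
\norm{f}_{\G^\lambda}^2=\sum_{k\in\mathbb Z}\int_\RR\e^{2\lambda(|k|+|\eta|)^s}|\hat f(k,\eta)|^2\,\dd\eta,\qquad f_0=\frac1{2\pi}\int_\TT f\,\dd x,\qquad f_{\neq}=f-f_0,
\]
and set
\[
\Phi(t,y)=\int_0^tu_0^x(\tau,y)\,\dd\tau,\qquad f^\sharp(t,x,y)=f(t,x+ty+\Phi(t,y),y).
\]

\begin{theorem}\label{thm:main}
Let $\beta>0$, $1/2<s\leq1$, $\lambda_0>\lambda'>0$ and $0<\gamma<\gamma_\beta$. There is $\eps_0\in(0,1)$, depending only on these parameters, with the following property. Assume that $u^{in}$ is divergence free and
\[
\norm{u^{in}}_{L^2}+\norm{\omega^{in}}_{\G^{\lambda_0}}+\norm{\theta^{in}}_{\G^{\lambda_0}}\leq\eps\leq\eps_0,
\]
and define
\[
T_*=\infty\quad\text{if }2s+\gamma\geq2,\qquad T_*=\eps^{-\frac1{2-2s-\gamma}}\quad\text{if }2s+\gamma<2.
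\]
Then the solution of \eqref{eq:B} is smooth on $[0,T_*)$, and on this interval
\begin{gather}
\norm{u_0^x}_{\G^{\lambda'}}+\norm{\theta_0}_{\G^{\lambda'}}\lesssim\eps,\label{eq:main0}\\
\jap t^{-1}\norm{\omega^\sharp}_{\G^{\lambda'}}+\norm{\theta_{\neq}^\sharp}_{\G^{\lambda'}}+\norm{(u^x_{\neq})^\sharp}_{\G^{\lambda'}}+\jap t\norm{(u^y)^\sharp}_{\G^{\lambda'}}\lesssim\eps\jap t^{-\gamma}.\label{eq:main1}
\end{gather}
In particular, small solutions are global and undergo inviscid damping whenever
\[
s>s_\beta:=1-\frac{\gamma_\beta}2 .
\]
\end{theorem}

The threshold is $s_\beta=3/4$ for $\beta\geq1/2$, and analytic data are covered for every $\beta>0$. The loss in the decay exponent can be removed afterwards.

\begin{theorem}\label{thm:rates}
In the setting of Theorem \ref{thm:main}, the following hold on $[0,T_*)$.
\begin{enumerate}
\item[(i)] If $\beta\neq1/2$, then \eqref{eq:main1} holds with right-hand side $\eps\jap t^{-\gamma_\beta+K\eps}$, with $K$ independent of $\eps$.
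\item[(ii)] If $\beta>1/2$, then
\[
\jap t^{-1}\norm{(\omega_{\neq},\nabla\theta_{\neq})}_{L^2}+\norm{(u^x_{\neq},\theta_{\neq})}_{L^2}+\jap t\norm{u^y}_{L^2}\lesssim\eps\jap t^{-1/2}.
\]
\item[(iii)] Let $\beta>1/2$ and $\delta_0>0$. If $\norm{\omega^{in}_{\neq}}_{H^{-1}}+\norm{\theta^{in}_{\neq}}_{L^2}\geq\delta_0\eps$, and $\eps$ is small also in terms of $\delta_0$, then
\[
\norm{(\omega_{\neq},\nabla\theta_{\neq})}_{L^2}\gtrsim\delta_0\eps\jap t^{1/2}.
\]
If moreover $T_*=\infty$, then $\limsup_{t\to\infty}t^{-1/2}\sup_{x,y}\de_y\theta(t,x,y)>0$.
\end{enumerate}
\end{theorem}

For $\beta>1/2$ these statements contain the main theorem of \cite{BBCZD}, since $\jap t^{K\eps}$ is bounded on polynomial time scales. They lengthen its time interval for every $s>1/2$: the lifespan is infinite if $s>3/4$, and otherwise it is at least $\eps^{-q}$ for any $q<2/(3-4s)$. The last assertion of (iii) says that the vertical density gradient $\de_y\theta-1$ takes arbitrarily large values of the unstable sign.

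The secondary instability does exist, and it accounts for the exponents above. Let $U$ be a real, mean-free function on $\TT$. Then \eqref{eq:Bvort} has the plane wave solutions (compare \cite{Zil})
\begin{equation}\label{eq:wave}
\omega=\eps\wa(t)U'(x-ty),\quad\theta=\eps\wb(t)U(x-ty),\qquad\dot\wa=-\beta^2\wb,\quad\dot\wb=\frac{\wa}{1+t^2}.
\end{equation}

\begin{theorem}\label{thm:inst}
Let $\beta>0$. There are a trigonometric polynomial $U$, a pair $(\wa,\wb)$ as in \eqref{eq:wave} and $K\geq1$ such that the following holds whenever $0<\eps\leq1$ and $\eps T^{1-\gamma_\beta}\geq K$. The linearization of \eqref{eq:B} around \eqref{eq:wave} has a nonzero solution whose datum is $\e^{i\eta y}$ times a trigonometric polynomial in $x$, with frequencies $|k|+|\eta|\leq KT^2$, and which satisfies
\[
\sup_{0\leq t\leq KT}\norm{(u,\theta)(t)}_{L^2_x}\geq\exp\big(K^{-1}\eps T^{2-\gamma_\beta}\big)\norm{(u,\theta)(0)}_{L^2_x}.
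\]
\end{theorem}

At these frequencies a Gevrey weight has size $\exp(O(T^{2s}))$. The amplification beats it as soon as $\eps T^{2-2s-\gamma_\beta}\gg1$, which matches both $s_\beta$ and the exponent of $T_*$ as $\gamma\to\gamma_\beta$. However, Theorem \ref{thm:inst} is a linear statement, in the spirit of \cite{DZ}, about waves that do not decay in $y$. We do not prove nonlinear instability for $s<s_\beta$, and global existence at $s=s_\beta$ is left open.

\subsection{Organization of the article}
Section \ref{sec:outline} explains the strategy and states the induction step, Proposition \ref{prop:step}. Theorems \ref{thm:main} and \ref{thm:rates} are deduced from it in Section \ref{sec:proof}. The induction step is proved in Sections \ref{sec:app}--\ref{sec:high}, which deal with low, intermediate and high frequencies. Section \ref{sec:inst} contains the proof of Theorem \ref{thm:inst} and can be read independently.

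\subsection{Notations and conventions}
Frequencies are written $\kk=(k,\eta)$ and $\kl=(\ell,\eta')$, with $|\kk|=|k|+|\eta|$. We set $\jap a=(1+|a|^2)^{1/2}$ and $(a_1,a_2)^\perp=(-a_2,a_1)$. A Fourier multiplier is identified with its symbol, and $\Pi_R$ is the sharp projection onto $|\kk|\leq R$. We write $\norm\cdot$ for the $L^2$ norm and
\[
\norm f_\lambda=\norm{\jap\kk^8\e^{\lambda|\kk|^s}f}.
\]
The letter $C$ appears only in exponents and always denotes an \emph{absolute} constant.

\section{Outline of the proof}\label{sec:outline}

\subsection{Change of coordinates}
Given a real function $h(t,v)$ with $|\de_vh|\leq1/2$, we introduce
\[
x=z+tv,\qquad y=v+h(t,v),\qquad b=1+\de_vh,\qquad c=1/b,\qquad\de_L=\de_v-t\de_z.
\]
We do not distinguish a function from its expression in $(z,v)$, and vector fields keep their Cartesian components. From now on norms and multipliers refer to $(z,v)$, a prime denotes $\de_v$, and $\de_t$ or a dot denotes the time derivative at fixed $(z,v)$. The Eulerian time derivative is $\de_t-v\de_x-\dot h\de_y$. We use three gradients:
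\[
\nabla=(\de_x,\de_y)=(\de_z,c\de_L),\qquad\nabla_L=(\de_z,\de_L),\qquad\de=(\de_z,\de_v).
\]

For $t\geq1$ we describe a pair $(u,\theta)$ by the decaying variables $X$ and the slow variables $Y$,
\[
X=\big(tu^y,\ \theta_{\neq},\ b(u_0^x+h)\big),\qquad Y=(h,\theta_0).
\]
Here $X_1,X_2$ have zero average in $z$, and $X_3,Y$ depend on $v$ only. Conversely, any such $X,Y$ determine a divergence-free velocity and a density:
\begin{equation}\label{eq:fromX}
V=(v+cX_3-c\de_L\psi,\ \de_z\psi),\qquad\psi=t^{-1}\de_z^{-1}X_1,\qquad\theta=Y_2+X_2.
\end{equation}
The vorticity is given by $\omega_0=1-c-c(cX_3)'$ and
\begin{equation}\label{eq:omegaX}
\omega_{\neq}=tc^2\de_zX_1+\mathcal PX_1,\qquad\mathcal P=-2c^2\de_v-cc'+t^{-1}\big(\de_z^2+(c\de_v)^2\big)\de_z^{-1}.
\end{equation}
If $t\dot h=-X_3$, the material derivative associated with \eqref{eq:fromX} is
\begin{equation}\label{eq:defB}
\de_t+B\cdot\de,\qquad B=t^{-1}c\,\big(-\de_v\de_z^{-1}X_1,\ X_1+X_3\big).
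\end{equation}
With this choice of $h$ we recover the coordinates of Bedrossian and Masmoudi \cite{BM}. We shall impose it only on an approximate solution, so that $h$ has very low frequency.

\subsection{The linearized dynamics}
At frequencies much smaller than $t$, the equations reduce at leading order to $t\dot X=\sM(Y)X$ (see Section \ref{sec:app}), where
\[
\sM(Y)=\begin{pmatrix}-1&-\beta^2b^2&0\\1-cY_2'&0&0\\0&0&-1\end{pmatrix}.
\]
The eigenvalues of $\sM(0)$ are $-\frac12\pm(\frac14-\beta^2)^{1/2}$ and $-1$. Increasing $\gamma$ only strengthens the theorems, so we assume $\gamma\geq\frac34\gamma_\beta$. We fix $\gamma<\gamma_1<\gamma_2<\gamma_\beta$ and an inner product on $\RR^3$ for which
\begin{equation}\label{eq:Lyap}
(\sM(0)X,X)\leq-\gamma_2|X|^2.
\end{equation}
It is used in all norms of $X$.

\subsection{The nonlinear growth mechanism}
This subsection is motivation only. For $t\approx T$, the perturbation is close to a parallel flow of amplitude $\eps T^{-\gamma_\beta}$ oscillating on the vertical scale $1/T$. A disturbance with horizontal wavenumber $k\lesssim T$ may grow at the Kelvin--Helmholtz rate $\eps T^{-\gamma_\beta}k$. To do so it must have $\eta\approx kT$, so its initial size is $\exp(-\lambda(kT)^s)$. The worst case is $k\approx T$, where a growth $\exp(\eps T^{2-\gamma_\beta})$ competes with a seed $\exp(-\lambda T^{2s})$. This gives the condition $\eps T^{2-2s-\gamma_\beta}\ll1$.

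Thus the growth should be governed by the amplitude of the velocity and not by its gradient, as in Howard's semicircle theorem \cite{How}. To see this in an energy estimate we use the Lagrangian displacement of Frieman and Rotenberg \cite{FR}, which is the time-dependent form of Howard's unknown. Passing to this unknown and back costs powers of $T$. We therefore work on dyadic intervals $[T,2T]$, and first solve a Galerkin system for the frequencies below $T^\kappa$, with $\kappa$ small. After a slight loss of Gevrey radius, the remainder is smaller than every power of $T$, and polynomial losses become harmless. The use of successive approximations with summable losses recalls \cite{MV}. As in \cite{MV,GNR}, echoes are controlled by the decreasing radius, and the weights built on toy models in \cite{BM,BBCZD} are not needed.

\subsection{The induction proposition}
We choose, in this order, a small $\kappa>0$, a large time $T_0$, a constant $K_0=K_0(T_0)$ and a small $\eps_0$. For $T_0\leq T<T_*$ we set
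\[
\eps_1=K_0\eps,\quad N=T^\kappa,\quad M=T^2,\quad\delta=T^{-\kappa/4},\quad\varrho=\eps_1T^{-1-\gamma_1},\quad\err=\eps_1\e^{-T^{\kappa/4}}.
\]
Note that $\delta N^s\geq T^{\kappa/4}$ and $\delta^{-1}\leq N$. In Proposition \ref{prop:step} and its proof, implicit constants may depend on $\kappa$ and on the parameters of Theorem \ref{thm:main}, but not on $T_0,K_0,T,\eps$. We write
\[
f\preceq g\quad\text{for}\quad f\lesssim N^Cg.
\]
Finitely many absolute exponents $C$ occur. The parameters can be chosen so that, for all of them, $N^C\leq T^{(\gamma_1-\gamma)/2}$ and
\begin{equation}\label{eq:small}
\eps_1+N^C\big(T^{-\gamma_1}+T^{1-2s}+\varrho T^{3-2s}\big)\ll1,
\end{equation}
uniformly in $T_0\leq T<T_*$. For the last term, put $j=(\gamma_1-\gamma)/2$. Since $2-2s-\gamma<1$ and $\eps T^{2-2s-\gamma}\leq1$,
\[
N^C\varrho T^{3-2s}\leq K_0\eps T^{2-2s-\gamma-j}\leq K_0\eps^j\big(\eps T^{2-2s-\gamma}\big)^{1-j}\leq K_0\eps^j.
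\]
This is the only use of the restriction $T<T_*$.

\begin{proposition}\label{prop:step}
Let $T_0\leq T<T_*$ and $\lambda'+3\delta\leq\lambda\leq\lambda_0$. Assume that the solution exists in $H^\infty$ up to time $T$, and that for some $h(T)=\Pi_Nh(T)$,
\begin{equation}\label{eq:H}
\max\big\{T^{\gamma_1}\norm{X(T)}_\lambda,\ \norm{\jap{\de_v}Y(T)}_\lambda\big\}\leq(2-T^{-\kappa})\eps_1.
\end{equation}
Then the solution and $h=\Pi_Nh$ extend to $[T,2T]$, and on this interval
\begin{equation}\label{eq:H2}
\max\big\{t^{\gamma_1}\norm{X(t)}_{\lambda-3\delta},\ \norm{\jap{\de_v}Y(t)}_{\lambda-3\delta}\big\}\leq\big(2-(2T)^{-\kappa}\big)\eps_1.
\end{equation}
Moreover, there are $\bar X$ and $\bar Y=(h,\vartheta)$ on $[T,2T]$ such that $t\dot h=-\bar X_3$ and
\begin{gather}
\norm{t\de_t\bar X-\sM(\bar Y)\bar X}_{\lambda-3\delta}\lesssim\eps_1T^{-2\gamma},\qquad\norm{t\de_t\jap{\de_v}\bar Y}_{\lambda-3\delta}\lesssim\eps_1T^{-\gamma},\label{eq:ODE}\\
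\norm{X-\bar X}_{\lambda-3\delta}+\norm{\jap{\de_v}(Y-\bar Y)}_{\lambda-3\delta}\leq\eps_1T^{-3}.\label{eq:close}
\end{gather}
\end{proposition}

\subsection{Two standard tools}
We use the classical local theory: data $(u^{in},\theta^{in})\in H^\infty$ generate a unique $H^\infty$ solution of \eqref{eq:B}, which continues as long as its $H^3$ norm stays bounded. This follows from the usual energy method, see \cite{CN}; the operator $y\de_x$ is skew and its commutators with derivatives have constant coefficients. We also use the following form of the Gevrey product and commutator estimates.

\begin{lemma}\label{lem:tr}
Let $0\leq\lambda\leq\lambda_0$, $M'\geq1$, $\Lambda=\min\{|\kk|,M'\}^s$ and $A=\jap\kk^8\e^{\lambda\Lambda}$. For real $f,g,B\in H^\infty$, uniformly in $\lambda$ and $M'$,
\[
\norm{A(fg)}\lesssim\norm{Af}\norm{Ag},\qquad|\jap{Af,A(B\cdot\de f)}|\lesssim\norm{AB}\,\norm{(1+\Lambda)^{1/2}Af}^2.
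\]
\end{lemma}

\begin{proof}
The first bound follows from Young's inequality, and it holds with any nonnegative subadditive function in place of $\lambda\Lambda$. For the second, integration by parts reduces matters to the commutator $[A,B]\cdot\de$. If $|\kk-\kl|\leq|\kl|/2$, then $\Lambda(\kk)\approx\Lambda(\kl)$, and the mean value theorem gives
\[
|A(\kk)-A(\kl)||\kl|\lesssim|\kk-\kl|\e^{\lambda\Lambda(\kk-\kl)}(1+\Lambda(\kl))A(\kl).
\]
Otherwise $(A(\kk)+A(\kl))|\kl|\lesssim A(\kk-\kl)|\kl|\e^{\lambda\Lambda(\kl)}$. Young's inequality concludes both cases.
\end{proof}

In particular, if $\de_tf+B\cdot\de f=g$ and $-\dot\lambda$ exceeds a large multiple of $\norm{AB}$, then
\begin{equation}\label{eq:tr}
\frac{\dd}{\dd t}\norm{Af}\lesssim\norm{AB}\norm{Af}+\norm{Ag}.
\end{equation}
The cut-off $M'$ makes all norms finite. We always let $M'\to\infty$ at the end.

\section{Proof of the main theorems}\label{sec:proof}

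Here we assume Proposition \ref{prop:step}. Fix $\lambda'<\lambda_4<\lambda_3<\lambda_2<\lambda_1<\lambda_0$, and take $T_0$ so large that $3\sum_{j\geq0}(2^jT_0)^{-\kappa/4}\leq\lambda_2-\lambda_3$. In this section constants may depend on $T_0$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
On $[0,T_0]$ take $h=0$, so that $D=\de_t+(u^x-tu^y,u^y)\cdot\de$. Let the radius in $A$ decrease linearly from $\lambda_1$ to $\lambda_2$, and set
\[
\mathcal E=\norm u^2+\beta^2\norm\theta^2+\norm{A(\omega,\nabla\theta)}^2.
\]
Then $\norm{A(u,\theta,\nabla u)}^2\lesssim\mathcal E$. Apply \eqref{eq:tr} to $D\omega=-\beta^2\de_x\theta$ and to $D\de_j\theta=\de_ju^y-\de_jV\cdot\nabla\theta$, $j\in\{x,y\}$, and use the $L^2$ energy identity for \eqref{eq:B}. This gives $\dot{\mathcal E}\lesssim\mathcal E$ as long as $\mathcal E$ is small. Hence $\mathcal E\lesssim\eps^2$ on $[0,T_0]$, and \eqref{eq:H} holds for $T=T_0$, $\lambda=\lambda_2$ and a suitable $K_0$.

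Now apply Proposition \ref{prop:step} at the successive times $2^jT_0<T_*$. For $T_0\leq t<T_*$ we obtain
\begin{equation}\label{eq:XY}
\norm X_{\lambda_3}\lesssim\eps t^{-\gamma_1},\qquad\norm{\jap{\de_v}Y}_{\lambda_3}\lesssim\eps.
\end{equation}
By \eqref{eq:fromX}, \eqref{eq:omegaX} and $u^x_0=cX_3-h$, the bounds \eqref{eq:main0}--\eqref{eq:main1} hold on $[0,T_*)$ for the unknowns written in the variables $(z,v)$, in the norm $\norm\cdot_{\lambda_4}$.

It remains to change variables. We have
\[
(x-ty-\Phi,\ y)=(z,v)+\mathsf d,\qquad\mathsf d=(\mathsf d_1,h),\qquad\mathsf d_1=tv-ty-\Phi(t,y).
\]
For $t\leq T_0$, $\mathsf d_1=-\Phi$. For $t\geq T_0$, the time derivative of $v$ at fixed $y$ is $-c\dot h=c\bar X_3/t$, so that
\[
(\de_t+t^{-1}c\bar X_3\de_v)\mathsf d_1=c\bar X_3-h-u_0^x=c(\bar X_3-X_3).
\]
By \eqref{eq:XY} and \eqref{eq:close}, the $\norm\cdot_{\lambda_3}$ norms of the velocity and of the source have time integrals $O(\eps)$. Thus \eqref{eq:tr} gives $\norm{\mathsf d}_{\lambda_4}\lesssim\eps$.

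Fix $t$. For a function $f$ and $\tau\in[0,1]$, let $f_\tau=f\circ(\mathrm{id}+\tau\mathsf d)^{-1}$. Then $\de_\tau f_\tau+\mathsf d_\tau\cdot\de f_\tau=0$. We use \eqref{eq:tr} with a radius decreasing linearly from $\lambda_4$ to $\lambda'$, first for $f=\mathsf d$ (with a continuity argument) and then for general $f$. It yields $\norm{f_1}_{\lambda'}\lesssim\norm f_{\lambda_4}$. Since $f_1=f^\sharp$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rates}]
Let $W=(\bar X_1,\bar X_2)$, defined on each dyadic interval. By \eqref{eq:close}, $W$ and $\jap{\de_v}\bar Y$ have jumps of size $O(\eps t^{-3})$ at the dyadic times. By \eqref{eq:ODE}, the upper left $2\times2$ block of $\sM(\bar Y)$ has a limit $\sM_*(v)$ as $t\to T_*$, and differs from it by $O(\eps t^{-\gamma})$. Therefore, between the jumps,
\begin{equation}\label{eq:W}
\norm{t\dot W-\sM_*W}_{\lambda_3}\lesssim\eps t^{-2\gamma}\leq\eps t^{-\frac32\gamma_\beta}.
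\end{equation}
The matrix $\sM_*$ is $O(\eps)$-close in $\norm\cdot_{\lambda_3}$ to the corresponding block of $\sM(0)$, which is diagonalizable if $\beta\neq1/2$. By Gr\"onwall's lemma, multiplication by $\tau^{\sM_*}$ then has norm $\lesssim\tau^{-\gamma_\beta+K\eps}$ for $\tau\geq1$. Duhamel's formula gives $\norm W_{\lambda_3}\lesssim\eps t^{-\gamma_\beta+K\eps}$, and (i) follows as in the previous proof.

Let $\beta>1/2$. Then $\sM_*(v)+\frac12$ is real and trace free, with determinant $\beta^2-\frac14+O(\eps)>0$. Hence $t^{\sM_*(v)+1/2}$ and its inverse are bounded, uniformly in $t$ and $v$. By \eqref{eq:W}, the function $\widetilde W=t^{-\sM_*}W$ satisfies
\begin{equation}\label{eq:Cauchy}
\norm{\de_z^j(\widetilde W(t)-\widetilde W(t'))}_{L^2\cap L^\infty}\lesssim\eps(t')^{-1/4},\qquad T_0\leq t'\leq t,\quad j=0,1,
\end{equation}
and $|\de_z^jW|\approx t^{-1/2}|\de_z^j\widetilde W|$ pointwise. Moreover, in $L^2\cap L^\infty$,
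\begin{equation}\label{eq:lead}
u^x_{\neq}=cW_1+O(\eps/t),\qquad\omega_{\neq}=tc^2\de_zW_1+O(\eps),\qquad\nabla\theta=-tc\,\de_zW_2\,e_2+O(\eps).
\end{equation}
Together with \eqref{eq:close}, this proves (ii).

For (iii) we recall \cite[Theorem 1.1]{BCZD}, also stated as \cite[Theorem 2]{BBCZD}. Let $\beta>1/2$, $k\neq0$ and $p=k^2+(\eta-kt)^2$. For the linearized problem in the variables $(x-ty,y)$, the quantity $p^{-1/2}|\hat\omega|^2+p^{1/2}|\hat\theta|^2$ stays comparable to its initial value. Since $p(t)p(0)\gtrsim\jap t^2$, the linear solution satisfies the lower bound in (iii). On a fixed interval $[0,T_1]$, the true solution differs from the linear one by $O_{T_1}(\eps^2)$ in $H^1$, so it satisfies the same bound there if $\eps$ is small. Choose $T_1\geq T_0$ with $T_1^{-1/4}\ll\delta_0$. By \eqref{eq:lead} we have $\norm{\de_z\widetilde W(T_1)}\gtrsim\delta_0\eps$. By \eqref{eq:Cauchy} this persists for $t\geq T_1$, and \eqref{eq:lead} gives the lower bound.

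If $T_*=\infty$, then $\de_z\widetilde W$ converges uniformly to a limit that takes a value $w_*\neq0$ at some point $(z_*,v_*)$. The curve $t^{\sM_*(v_*)+1/2}w_*$ runs around an ellipse centered at the origin, periodically in $\log t$. Its second component therefore equals a fixed negative number along a sequence $t_n\to\infty$. The last claim follows from \eqref{eq:lead}.
\end{proof}

\section{The approximate solution}\label{sec:app}

We begin the proof of Proposition \ref{prop:step}, and write $\Pi=\Pi_N$. We look for $\bar X=\Pi\bar X$ and $\bar Y=(h,\vartheta)=\Pi\bar Y$, with data $\Pi X(T)$ and $\Pi Y(T)$ and with $t\dot h=-\bar X_3$. They define $\bar V=(y,0)+\bar u$, $\bar\psi$, $\bar\theta$, $\bar\omega$ and $\bar D=\de_t+B\cdot\de$ through \eqref{eq:fromX}--\eqref{eq:defB}. The acceleration and the residuals are
\[
a=\bar D\bar V,\qquad R_\theta=\bar D(\bar\theta-y),\qquad R_\omega=\curl(a+\beta^2\bar\theta e_2)=\bar D\bar\omega+\beta^2\de_z\bar\theta.
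\]
Since $(R_\omega)_0=-\de_ya_0^x$, the vector field $R=(a_0^x,\de_z^{-1}(R_\omega)_{\neq})$ satisfies $\curl R=R_\omega$. The Galerkin system is
\begin{equation}\label{eq:Gal}
\Pi(b^2R_\omega)_{\neq}=0,\qquad\Pi R_\theta=0,\qquad\Pi(ba_0^x)=0,\qquad t\dot h=-\bar X_3.
\end{equation}

\begin{lemma}\label{lem:Gal}
System \eqref{eq:Gal} has a smooth solution on $[T,2T]$. It satisfies \eqref{eq:ODE}, $\norm{\de_t(\bar X,\bar Y)}_\lambda\preceq\varrho$, and
\begin{equation}\label{eq:Galbd}
\max\big\{t^{\gamma_1}\norm{\bar X}_\lambda,\ \norm{\jap{\de_v}\bar Y}_\lambda\big\}\leq(2-T^{-\kappa}+T^{-2\kappa})\eps_1.
\end{equation}
\end{lemma}

\begin{proof}
We work in the open set $\norm{\bar X}_\lambda<1$, $\norm{\jap{\de_v}\bar Y}_\lambda<3\eps_1$. There $\norm{c-1}_\lambda\lesssim\eps_1$, by a Neumann series. Since $c'=-c^2h''$, each derivative $\de$ of a polynomial in $c,\bar X,\bar Y$ costs at most a power of $N$. Using $t\dot c=c^2\bar X_3'$, we compute
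\begin{align*}
(b^2R_\omega)_{\neq}&=\de_z\big(t\de_t\bar X_1+\bar X_1+\beta^2b^2\bar X_2\big)+b^2\mathcal P\de_t\bar X_1\\
&\qquad+2c\bar X_3'\de_z\bar X_1+b^2\dot{\mathcal P}\bar X_1+b^2(B\cdot\de\bar\omega)_{\neq},\\
tR_\theta&=t\de_t\bar X_2+t\dot\vartheta-(1-c\vartheta')\bar X_1+c\vartheta'\bar X_3+tB\cdot\de\bar X_2,\\
tba_0^x&=t\de_t\bar X_3+\bar X_3+c\bar X_3\bar X_3'+tb\big(B\cdot\de(c\bar X_3-c\de_L\bar\psi)\big)_0.
\end{align*}
Here $\norm{tB}_\lambda+\norm{\de_L\bar\psi}_\lambda\preceq\norm{\bar X}_\lambda$ and $\norm{\de\bar\omega}_\lambda\preceq1+t\norm{\bar X}_\lambda$. On the range of $\Pi$, the operators $\mathcal P$ and $t\dot{\mathcal P}$ have norm $\preceq1$. By \eqref{eq:small}, the operator $1+t^{-1}\Pi b^2\de_z^{-1}\mathcal P$ acting on $t\de_t\bar X_1$ is therefore invertible. Thus \eqref{eq:Gal} is a smooth ordinary differential equation in a Hilbert space, and
\begin{equation}\label{eq:Galode}
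\norm{t\de_t\bar X-\Pi(\sM(\bar Y)\bar X)}_\lambda\preceq(t^{-1}+\norm{\bar X}_\lambda)\norm{\bar X}_\lambda,\qquad\norm{t\de_t\jap{\de_v}\bar Y}_\lambda\preceq\norm{\bar X}_\lambda.
\end{equation}
We also have $\norm{\sM(\bar Y)-\sM(0)}_\lambda\lesssim\eps_1$, with no power of $N$. As long as $\norm{\bar X}_\lambda\leq3\eps_1T^{-\gamma_1}$, we deduce from \eqref{eq:Lyap} and \eqref{eq:small} that $t^{\gamma_1}\norm{\bar X}_\lambda$ is nonincreasing, and that $\jap{\de_v}\bar Y$ varies by at most $\eps_1T^{-2\kappa}$. This gives existence on $[T,2T]$, \eqref{eq:Galbd} and the bound on the time derivatives. Finally, \eqref{eq:ODE} follows from \eqref{eq:Galode} and $\norm{(1-\Pi)f}_{\lambda-\delta}\leq\e^{-\delta N^s}\norm f_\lambda$.
\end{proof}

The approximate solution is analytic. We measure the coefficients built from it in the norm
\[
[f]=\norm{\jap\kk^8\e^{\phi^*}f},\qquad\phi^*(\kk)=(\lambda-2\delta)|\kk|^s+\delta N^{s-1}|\kk|.
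\]
We write $\tu=u-\bar u$, $\tth=\theta-\bar\theta$ and $\tilde f=(\tu,\tth)$.

\begin{lemma}\label{lem:coef}
On $[T,2T]$, for $|\alpha|\leq2$,
\begin{gather}
[b-1]+[c-1]+[\vartheta']\lesssim\eps_1,\qquad[\de^\alpha(c-1)]\preceq1,\label{eq:c1}\\
[\de^\alpha f]\preceq\varrho\quad\text{for }f\in\{B,\ T\dot B,\ \dot c,\ T\ddot c,\ a,\ T^{-1}\bar X_2\},\label{eq:c2}\\
[\nabla(\bar u,\bar\theta)]+T^{-1}[\nabla^2(\bar u,\bar\theta)]\preceq1+T^2\varrho,\label{eq:c3}\\
[(R,R_\omega,R_\theta,\nabla R_\theta)]+\norm{(\tilde f,\nabla\tilde f)(T)}_{\lambda-2\delta}\lesssim T^C\err.\label{eq:c4}
\end{gather}
\end{lemma}

\begin{proof}
Let $[\cdot]_+$ be defined with $\phi^*+\delta|\kk|^s$ in place of $\phi^*$. Both exponents are subadditive, so both norms satisfy the product estimate. On the range of $\Pi$, both are bounded by $\norm\cdot_\lambda$. This gives \eqref{eq:c1}. Each function in \eqref{eq:c2} is a sum of products that contain a factor $t^{-1}\bar X$ or $\de_t\bar X$, possibly differentiated, and otherwise factors of size $\preceq1$. For $a$, this is seen from
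\[
a=(B_2,0)+\bar D(c\bar X_3-c\de_L\bar\psi,\ \de_z\bar\psi),\qquad\de_L\bar\psi=-\bar X_1+t^{-1}\de_v\de_z^{-1}\bar X_1.
\]
So \eqref{eq:c2} follows from Lemma \ref{lem:Gal}. Next, $(\bar u,\bar\theta)$ is the sum of $(-h,0,\vartheta)$, which does not depend on $z$, and of terms of size $\preceq T\varrho$. On the latter each derivative $\nabla$ costs $\preceq T$. This proves \eqref{eq:c3}.

The functions $(b^2R_\omega)_{\neq}$, $R_\theta$, $ba_0^x$ and their first derivatives are $O(\eps_1T^C)$ in $[\cdot]_+$. By \eqref{eq:Gal} they have no frequencies in $|\kk|\leq N$, so passing to $[\cdot]$ gains the factor $\e^{-\delta N^s}$. Multiplying by powers of $c$ gives the bound on the residuals. Finally, by \eqref{eq:fromX}, $(\tilde f,\nabla\tilde f)(T)$ depends linearly on at most two derivatives of $(1-\Pi)(X,Y)(T)$. It remains to note that $|\kk|^2\e^{-2\delta|\kk|^s}\lesssim\delta^{-4}\e^{-\delta N^s}$ for $|\kk|>N$.
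\end{proof}

\section{Bound on the displacement}\label{sec:disp}

In this section and the next, $[T,T']\subset[T,2T]$ is an interval on which the solution exists. Subtracting the equations, we find
\begin{equation}\label{eq:diff}
\curl\big(\bar D\tu+\tu\cdot\nabla\bar V+\beta^2\tth e_2-F\big)=0,\qquad\bar D\tth+\tu\cdot\nabla(\bar\theta-y)=F_\theta,
\end{equation}
where $F=-R-\tu\cdot\nabla\tu$ and $F_\theta=-R_\theta-\tu\cdot\nabla\tth$. Define
\begin{gather*}
\lambda(t)=\lambda-2\delta-\delta\,\frac{t-T}T,\qquad\nu(\kk)=\frac1T\Big(1+\delta\max\{|\kk|^s,M^{s-1}|\kk|\}\Big),\\
\phi(t,\kk)=\lambda(t)\min\{|\kk|,M\}^s-\frac{t-T}T\Big(1+\delta M^{s-1}(|\kk|-M)_+\Big).
\end{gather*}
Then $\de_t\phi=-\nu$, the weight $\e^\phi$ is bounded, and
\begin{equation}\label{eq:mod}
|\phi(t,\kk)-\phi(t,\kl)|\leq\phi^*(\kk-\kl),\qquad\nu(\kk)\lesssim\jap{\kk-\kl}\nu(\kl).
\end{equation}
The goal of this section is the following linear estimate for \eqref{eq:diff}.

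\begin{proposition}\label{prop:disp}
Let $\cF=\norm{(\e^\phi\tilde f)(T)}+\sup_{[T,T']}\norm{\e^\phi(F,F_\theta)}$. Then
\[
\cL:=\sup_{[T,T']}\norm{\Pi_M\tilde f(t)}_{\lambda(t)}\lesssim T^C\cF.
\]
\end{proposition}

We shall often use the following consequence of Young's inequality. If a weight satisfies $m(\kk)\lesssim\jap{\kk-\kl}^6\e^{\phi^*(\kk-\kl)}m(\kl)$, then
\begin{equation}\label{eq:mult}
\norm{m(fg)}\lesssim[f]\,\norm{mg}.
\end{equation}
When $f$ depends on $v$ only, the hypothesis is needed only for $k=\ell$.

\subsection{The equation for the displacement}
Define $\xi$ and $r$ by
\begin{equation}\label{eq:xi}
\bar D\xi-\xi\cdot\nabla\bar V=\tu,\qquad\xi(T)=0,\qquad r=\tth+\xi\cdot\nabla(\bar\theta-y).
\end{equation}
The first equation is a linear transport equation with smooth bounded coefficients, so $\xi\in C^2_tH^\infty_{z,v}$. Its divergence gives $\bar D(\nabla\cdot\xi)=0$, hence $\nabla\cdot\xi=0$. The equation is equivalent to the commutation relation $[\bar D,\xi\cdot\nabla]=\tu\cdot\nabla$. Applying this relation to $\bar V$ and to $\bar\theta-y$, we get
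\begin{equation}\label{eq:FR}
\bar D\tu+\tu\cdot\nabla\bar V=\bar D^2\xi-\xi\cdot\nabla a,\qquad\bar Dr=F_\theta+\xi\cdot\nabla R_\theta.
\end{equation}
The large coefficient $\nabla\bar V$ has disappeared. The first equation in \eqref{eq:diff} becomes
\begin{equation}\label{eq:FR2}
\curl\Big(\bar D^2\xi+\beta^2(1-c\vartheta')\xi^ye_2-\xi\cdot\nabla(a+\beta^2\bar X_2e_2)+\beta^2re_2-F\Big)=0.
\end{equation}
The mean $\xi_0=(\xi_0^x,0)$ enjoys a further cancellation. Since $\curl(a+\beta^2\bar X_2e_2)=R_\omega$,
\begin{equation}\label{eq:zero}
\curl\big(\xi_0^x\de_x(a+\beta^2\bar X_2e_2)\big)=\curl\big((\xi_0^xR_\omega-a^x\de_y\xi_0^x)e_2\big).
\end{equation}

Let $J=\diag(1,b)$ and $\zeta=(b\xi^x,\xi^y)$. Then $\nabla_L\cdot\zeta=0$, and $\curl g=c\nabla_L^\perp\cdot(Jg)$ for every vector field $g$. We define $\hat\chi$, for almost every $\kk$, by
\[
\hat\zeta=iq^\perp\hat\chi,\qquad q=(k,\eta-kt).
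\]
Then $\xi_{\neq}\cdot\nabla f=c\{\chi_{\neq},f\}$, where $\{f,g\}=\de_zf\de_vg-\de_vf\de_zg$. Equations \eqref{eq:FR2} and \eqref{eq:zero} give
\begin{equation}\label{eq:zeta}
\nabla_L^\perp\cdot\big(\ddot\zeta+\beta^2\zeta_2e_2-S\big)=0,\qquad S=S_1+S_2+S_3+S_4,
\end{equation}
with
\begin{align*}
S_1&=\diag(1-c,1-b)\ddot\zeta+\beta^2(1-b+\vartheta')\zeta_2e_2,\\
S_2&=\diag(c,b)\ddot\zeta-J\bar D^2\xi,\\
S_3&=cJ\{\chi_{\neq},a\}+\beta^2\{\chi_{\neq},\bar X_2\}e_2-a^x\de_v\xi_0^x\,e_2,\\
S_4&=JF+b(\xi_0^xR_\omega-\beta^2r)e_2.
\end{align*}

Set $p=k^2+(\eta-kt)^2$, $d=|k|/\sqrt p$ and $\PP S=p^{-1/2}q^\perp\cdot\hat S$. Note that
\begin{equation}\label{eq:P}
|\PP S|\leq|\hat S|,\qquad|\PP(fe_2)|=d|\hat f|,\qquad|\dot p|\leq2dp.
\end{equation}
At each frequency, \eqref{eq:zeta} reads $\de_t(p\de_t\hat\chi)+\beta^2k^2\hat\chi=-i\sqrt p\,\PP S$. Hence the energy $E=p|\de_t\hat\chi|^2+\beta^2k^2|\hat\chi|^2$ satisfies
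\begin{equation}\label{eq:E}
\dot E\leq-\dot p|\de_t\hat\chi|^2+2|\PP S|\sqrt E\leq(-\dot p/p)_+E+2|\PP S|\sqrt E.
\end{equation}
Differentiating $\hat\zeta=iq^\perp\hat\chi$, and using the equation and $\beta>0$, we also get
\begin{equation}\label{eq:zE}
|\de_t\hat\zeta|+|\hat\zeta_2|\lesssim\sqrt E,\qquad|\de_t^2\hat\zeta|\lesssim d\sqrt E+|\PP S|.
\end{equation}

\subsection{The weights and their properties}
For $k\neq0$ we have $d=\jap{t-\eta/k}^{-1}$, and we define
\[
m_1=\min\Big\{\jap{(\eta/k-t)_+},\ 1+\frac2\nu\Big\},\qquad m_2=\exp\Big(-\kappa\int_T^td\,\dd t'\Big).
\]
For $k=0$ we have $d=0$, and we set $m_1=m_2=1$. Let
\[
w=\e^\phi m_1m_2,\qquad\mu=\nu+2\kappa d.
\]
The factor $m_1$ compensates the transient Orr growth when it is faster than the damping $\nu$; a multiplier of this type appears in \cite{BGM}. The factor $m_2$ absorbs the errors due to the mean profiles.

\begin{lemma}\label{lem:w}
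We have $N^{-2}\e^\phi\lesssim w\leq m_1\e^\phi\lesssim T\e^\phi$. Each $m\in\{m_1,m_2,d,\mu\}$ satisfies $m(k,\eta)\lesssim\jap{\eta-\eta'}m(k,\eta')$. Moreover,
\begin{equation}\label{eq:key}
\Big(1+\frac d\nu\Big)m_1\,\frac{\jap\kk}\nu\preceq T^{3-2s}.
\end{equation}
\end{lemma}

\begin{proof}
We have $\int_T^td\,\dd t'=\arsinh(t-\eta/k)-\arsinh(T-\eta/k)$, and $|\arsinh\tau-\arsinh\tau'|\leq2\log(1+|\tau-\tau'|)$. This gives $m_2\geq(1+T)^{-2\kappa}$ and the ratio bound for $m_2$. The other ratio bounds follow from $\jap\tau\lesssim\jap{\tau-\tau'}\jap{\tau'}$ and \eqref{eq:mod}. Also $1\leq m_1\leq1+2T$.

For \eqref{eq:key}, first note that $\jap\kk/\nu\lesssim\delta^{-1}TM^{1-s}=\delta^{-1}T^{3-2s}$ for all $\kk$. If $|\kk|<T/2$, then $m_1=1$ and $d\leq2/T\leq2\nu$, and we are done. If $|\kk|\geq T/2$, we use $dm_1\leq1$ to get $(1+d/\nu)m_1\leq1+3/\nu$. Since $s>1/2$,
\[
\jap\kk/\nu^2\lesssim\delta^{-2}T^2|\kk|^{1-2s}\lesssim\delta^{-2}T^{3-2s}.\qedhere
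\]
\end{proof}

By \eqref{eq:key} and \eqref{eq:small} we have in particular
\begin{equation}\label{eq:CK}
N^C\varrho\jap\kk\ll\nu(\kk).
\end{equation}

\subsection{The energy inequality}
The term $(-\dot p/p)_+$ in \eqref{eq:E} is nonzero only for $t<\eta/k$. There, either $m_1^2=p/k^2$ and the derivative of $m_1^2$ cancels it, or $d\leq\nu/2$ and it is at most $\nu$. Hence $\de_t(w^2E)\leq-\mu w^2E+2w^2|\PP S|\sqrt E$ almost everywhere, and
\[
\de_t(w^2E)+\tfrac12\mu w^2E\leq2\mu^{-1}w^2|\PP S|^2.
\]
Let $\norm\cdot_2$ be the $L^2$ norm in $(t,\kk)$, with $t\in[T,T']$, and let
\[
\cI=\norm{(w\sqrt E)(T)}+\norm{\mu^{-1/2}w\,\PP S}_2,
\]
which is finite. Integrating, and using \eqref{eq:zE} and $d\lesssim\mu$, we obtain
\begin{equation}\label{eq:I}
\sup_t\norm{w\sqrt E}+\norm{\mu^{1/2}w\sqrt E}_2+\norm{\mu^{-1/2}w\ddot\zeta}_2\lesssim\cI.
\end{equation}
Since $\zeta(T)=0$, we have $(\e^\phi\hat\zeta)(t)=\int_T^t\e^{-\nu(t-t')}(\e^\phi\de_t\hat\zeta)(t')\,\dd t'$. Set
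\[
Z=|\de_t\hat\zeta|+|\hat\zeta_2|+\nu|\hat\zeta|.
\]
Young's inequality in time, \eqref{eq:zE}, \eqref{eq:I} and Lemma \ref{lem:w} give
\begin{equation}\label{eq:Z}
\norm{\nu^{1/2}\e^\phi Z}_2\preceq\cI,\qquad\sup_t\norm{\e^\phi(\zeta,\dot\zeta)}\lesssim T^C\cI.
\end{equation}
At $t=T$ we have $\sqrt E=|\de_t\hat\zeta|$ and $\dot\zeta=(b\tu^x,\tu^y)$. So the first term in $\cI$ is $\lesssim T^C\cF$.

\subsection{The source terms}
We now bound the contribution of each $S_j$ to $\cI$.

\bullpar{Bound on $S_1$}
The coefficients depend on $v$ only. By \eqref{eq:mult}, Lemma \ref{lem:w}, \eqref{eq:c1} and \eqref{eq:P},
\begin{equation}\label{eq:S1}
\norm{\mu^{-1/2}w\,\PP S_1}_2\lesssim\eps_1\big(\norm{\mu^{-1/2}w\ddot\zeta}_2+\norm{\mu^{-1/2}wd\,\zeta_2}_2\big)\lesssim\eps_1\cI.
\end{equation}
No power of $N$ is lost here.

\bullpar{Bounds on $S_2$ and $S_3$}
We claim that
\begin{equation}\label{eq:claim}
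|\PP(S_2+S_3)|\leq\Big(1+\frac d\nu\Big)\jap\kk\,(\Gamma*Z),\qquad\text{with }\Gamma\geq0,\quad\norm{\jap\kk\e^{\phi^*}\Gamma}_{L^1}\preceq\varrho.
\end{equation}
Below, $\kk$ is the output frequency and $\kl$ is the frequency of $\zeta$. By \eqref{eq:mod}, the factors $\jap\kl$ and $1/\nu(\kl)$ can be replaced by $\jap\kk$ and $1/\nu(\kk)$ at the cost of $\jap{\kk-\kl}^2$, which the norm $[\cdot]$ absorbs.

For $S_2$, expand $\bar D^2=\de_t^2+2B\cdot\de\,\de_t+\dot B\cdot\de+(B\cdot\de)^2$ and recall that $\xi=(c\zeta_1,\zeta_2)$. The terms with $\ddot\zeta$ cancel. By \eqref{eq:c1} and \eqref{eq:c2}, what remains is a sum of terms of three types:
\[
f\de^\alpha\dot\zeta\ \ (|\alpha|\leq1,\ [f]\preceq\varrho),\qquad f\de^\alpha\zeta\ \ (|\alpha|\leq1,\ [f]\preceq\varrho/T),\qquad f\de^\alpha\zeta\ \ (|\alpha|\leq2,\ [f]\preceq\varrho^2).
\]
All satisfy \eqref{eq:claim}, because $1/T\leq\nu(\kl)$ and, by \eqref{eq:CK}, $\varrho\jap\kl\leq\nu(\kl)$.

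The first term of $S_3$ satisfies \eqref{eq:claim} because $[\de a]\preceq\varrho$ and $|\hat\chi(\kl)|=|\hat\zeta_2(\kl)|/|\ell|\leq Z(\kl)$ for $\ell\neq0$. The third term is vertical, so it gains the factor $d(\kk)$ by \eqref{eq:P}. It satisfies \eqref{eq:claim} because $[a]\preceq\varrho$ and $|\hat\zeta|\leq Z/\nu$.

In the second term of $S_3$ we only have $[\de\bar X_2]\preceq T\varrho$, so a factor $1/T$ must be gained. We have
\[
|\PP(\{\chi_{\neq},\bar X_2\}e_2)(\kk)|\lesssim\sum_{\ell\neq0}\int_\RR d(\kk)\,|\kl|\,|\hat\chi(\kl)|\,|\widehat{\de\bar X_2}(\kk-\kl)|\,\dd\eta'.
\]
On the support of the integrand, $k\neq\ell$ and $|\kk-\kl|\leq N\leq T/2$. Hence the two frequencies cannot both be resonant:
\[
\sqrt{p(\kk)}+\sqrt{p(\kl)}\geq|\eta-\eta'-(k-\ell)t|\geq T/2.
\]
If $\sqrt{p(\kk)}\geq T/4$, then
\[
d(\kk)|\hat\chi(\kl)|\leq\frac{4|k|}{T|\ell|}|\hat\zeta_2(\kl)|\preceq T^{-1}Z(\kl).
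\]
If $\sqrt{p(\kl)}\geq T/4$, then
\[
d(\kk)|\hat\chi(\kl)|\leq\frac4Td(\kk)|\hat\zeta(\kl)|\leq\frac4T\,\frac{d(\kk)}{\nu(\kl)}Z(\kl).
\]
This completes the proof of \eqref{eq:claim}.

Since $\mu\geq\nu$ and $w\leq m_1\e^\phi$, we deduce from \eqref{eq:claim}, \eqref{eq:key}, \eqref{eq:mod} and \eqref{eq:Z} that
\begin{equation}\label{eq:S23}
\norm{\mu^{-1/2}w\,\PP(S_2+S_3)}_2\preceq T^{3-2s}\norm{\nu^{1/2}\e^\phi(\Gamma*Z)}_2\preceq\varrho T^{3-2s}\cI.
\end{equation}

\bullpar{Bound on $S_4$}
By \eqref{eq:mult} and \eqref{eq:c2},
\[
|\jap{\e^\phi r,\e^\phi(B\cdot\de r)}|\preceq\varrho\norm{\jap\kk^{1/2}\e^\phi r}^2.
\]
By \eqref{eq:CK}, this is absorbed by the damping $\norm{\nu^{1/2}\e^\phi r}^2$ in the energy estimate for the second equation of \eqref{eq:FR}. Using $r(T)=\tth(T)$, \eqref{eq:c4} and \eqref{eq:Z}, we get
\begin{equation}\label{eq:S4}
\sup_t\norm{\e^\phi r}\lesssim T^C(\cF+\err\cI),\qquad\norm{\mu^{-1/2}w\,\PP S_4}_2\lesssim T^C(\cF+\err\cI).
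\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:disp}]
Estimates \eqref{eq:S1}, \eqref{eq:S23} and \eqref{eq:S4} give
\[
\cI\lesssim T^C\cF+\big(\eps_1+N^C\varrho T^{3-2s}+T^C\err\big)\cI.
\]
By \eqref{eq:small}, and since $T_0$ is large, $\cI\lesssim T^C\cF$. We recover $\tilde f$ from \eqref{eq:xi}:
\[
\tu=\dot\xi+B\cdot\de\xi-\xi\cdot\nabla\bar V,\qquad\tth=r-\xi\cdot\nabla(\bar\theta-y).
\]
Lemma \ref{lem:coef}, \eqref{eq:Z} and \eqref{eq:S4} then yield $\norm{\jap\kk^{-1}\e^\phi\tilde f}\lesssim T^C\cF$. On $|\kk|\leq M$ we have $\phi\geq\lambda(t)|\kk|^s-1$ and $\jap\kk^9\lesssim T^{18}$, which concludes the proof.
\end{proof}

\section{Bounds on the vorticity and the density gradient}\label{sec:high}

Above the frequency $M=T^2$, the decrease of the Gevrey radius dominates the full velocity gradient, and a standard energy estimate suffices. Let $A$ and $\Lambda$ be as in Lemma \ref{lem:tr}, with radius $\lambda(t)$ and $M'\geq M$. Note that $\e^\phi\leq A$ and $\norm{Af}\leq[f]$. Set
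\[
G=(\tilde\omega,\nabla\tth),\qquad\tilde\omega=\curl\tu,\qquad\cN=\sup_{[T,T']}\norm{A(\tilde f,\nabla\tilde f)}.
\]

\begin{proposition}\label{prop:high}
If $\cN\leq T^{-3}$, then $\cN\lesssim T^C(\cL+\err)$, uniformly in $M'$.
\end{proposition}

\begin{proof}
We have $\nabla_L\cdot\tu=(1-c)\de_L\tu^y$ and $\nabla_L^\perp\cdot\tu=\tilde\omega+(c-1)\de_L\tu^x$. Since $\norm{A(c-1)}\lesssim\eps_1$, it follows that
\begin{equation}\label{eq:ell}
\norm{A\nabla\tilde f}\approx\norm{A\nabla_L\tilde f}\approx\norm{AG}.
\end{equation}
For $|\kk|>M$ we have $\sqrt p\gtrsim|\kk|/T\geq T$. Therefore
\begin{equation}\label{eq:low}
\norm{A\tilde f}\lesssim\cL+T^{-1}\norm{AG}.
\end{equation}
Writing $c=1+(c-1)$ in the definition of $G$, we also find $\norm{\Pi_MAG}\lesssim T^C\cL+\eps_1\norm{AG}$. Since $\Lambda\geq T^{2s}$ for $|\kk|>M$, this gives
\begin{equation}\label{eq:Ghigh}
\norm{AG}\lesssim T^{-s}\norm{\Lambda^{1/2}AG}+T^C\cL.
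\end{equation}

The true material derivative is $D=\de_t+(B+\tilde B)\cdot\de$, with $\tilde B=(\tu^x-tc\tu^y,c\tu^y)$. By \eqref{eq:c2}, \eqref{eq:small} and $\cN\leq T^{-3}$, we have $\norm{A(B+\tilde B)}\ll\delta/T$. For $j\in\{x,y\}$,
\begin{align*}
D\tilde\omega&=-\beta^2\de_x\tth-\tu\cdot\nabla\bar\omega-R_\omega,\\
D\de_j\tth&=-\de_jV\cdot\nabla\tth-\de_j\tu\cdot\nabla(\bar\theta-y)-\tu\cdot\nabla\de_j\bar\theta-\de_jR_\theta.
\end{align*}
By \eqref{eq:c3}, \eqref{eq:c4} and \eqref{eq:ell},
\[
\norm{A(DG)}\preceq(1+T^2\varrho)\big(\norm{AG}+T\norm{A\tilde f}\big)+T^C\err.
\]
Lemma \ref{lem:tr} and \eqref{eq:low} now give
\[
\frac{\dd}{\dd t}\norm{AG}^2+\frac\delta T\norm{\Lambda^{1/2}AG}^2\preceq(1+T^2\varrho)\norm{AG}^2+T^C(\cL+\err)^2.
\]
We insert \eqref{eq:Ghigh} on the right. The resulting multiple of $\norm{\Lambda^{1/2}AG}^2$ is absorbed on the left, by \eqref{eq:small}, because
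\[
\frac T\delta(1+T^2\varrho)T^{-2s}\preceq T^{1-2s}+\varrho T^{3-2s}.
\]
Thus $\frac{\dd}{\dd t}\norm{AG}^2\lesssim T^C(\cL+\err)^2$. We conclude by \eqref{eq:c4}, \eqref{eq:ell} and \eqref{eq:low}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:step}]
By \eqref{eq:c4} and the product estimate, $\cF\lesssim T^C\err+\cN^2$. Propositions \ref{prop:disp} and \ref{prop:high} show that
\[
\cN\lesssim T^C(\err+\cN^2)\qquad\text{as long as }\cN\leq T^{-3}.
\]
The quantity $\cN$ is continuous in $T'$, and it is $\lesssim T^C\err$ for $T'=T$. Since $\err$ decays faster than every power of $T$, a continuity argument gives $\cN\lesssim T^C\err$ for every admissible $T'$, provided $T_0$ is large. In particular the $H^3$ norm stays bounded, and the solution extends to $[T,2T]$. Letting $M'\to\infty$, we obtain $\norm{(\tilde f,\nabla\tilde f)}_{\lambda-3\delta}\lesssim T^C\err$. Now
\[
X-\bar X=(t\tu^y,\tth_{\neq},b\tu_0^x),\qquad Y-\bar Y=(0,\tth_0),\qquad\de_v\tth_0=b\,\de_y\tth_0,
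\]
so \eqref{eq:close} holds. Together with \eqref{eq:Galbd} it implies \eqref{eq:H2}, since $T^{-2\kappa}+2T^{-2}\leq T^{-\kappa}-(2T)^{-\kappa}$ for $T\geq T_0$. The bounds \eqref{eq:ODE} were proved in Lemma \ref{lem:Gal}.
\end{proof}

\section{The secondary instability}\label{sec:inst}

We prove Theorem \ref{thm:inst}. The notation of this section is independent of Sections \ref{sec:outline}--\ref{sec:high}. We first find a Kelvin--Helmholtz mode that grows on an interval $[T,T']$. We then use the Hamiltonian structure to reach it from time $0$.

Let $z=x-ty$ and absorb $\eps$ into $(\wa,\wb)$. For perturbations $\e^{i\eta y}(\omega,\theta)(t,z)$ with $\eta>0$, put
\[
\alpha=\frac\eta{1+t^2},\qquad\mu=t\alpha,\qquad H=(\de_z-i\mu)^2-\alpha^2.
\]
The Laplacian becomes $\Delta_L=(1+t^2)H$. Introduce the skew operators
\[
\mathcal T=i\alpha\wa U,\qquad\mathcal B=i\eta\wa U'',\qquad\mathcal D=\de_z+i\eta\wb U'.
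\]
The linearized system is
\begin{equation}\label{eq:lin}
\de_t\begin{pmatrix}\omega\\\theta\end{pmatrix}=L\begin{pmatrix}\omega\\\theta\end{pmatrix},\qquad L=\begin{pmatrix}-\mathcal T+\mathcal B\Delta_L^{-1}&-\beta^2\de_z\\\mathcal D\Delta_L^{-1}&-\mathcal T\end{pmatrix}.
\end{equation}
The upper left entry of $L$ equals $\wa\cR$, where $\cR=\cR_{\alpha,\mu}=-i\alpha(U-U''H^{-1})$ is the Rayleigh operator. Conjugation by $\e^{iz}$ changes $\mu$ by $1$, so $L^2$ bounds that hold locally in $\mu$ hold uniformly.

\begin{lemma}\label{lem:Ray}
There are a real, mean-free trigonometric polynomial $U$ and $\alpha_0,\sigma>0$ with the following property. For all $\mu\in\RR$ and all $\alpha$ near $\alpha_0$, the spectrum of $\cR_{\alpha,\mu}$ on $L^2(\TT)$ avoids the line $\{\re=\sigma\}$ and meets $\{\re>\sigma\}$.
\end{lemma}

\begin{proof}
The operator $\cR$ is a compact perturbation of a skew operator, so its spectrum off the imaginary axis consists of eigenvalues $-i\alpha c$. We first take $\alpha=1$, a large period $P$, and a profile supported in $[-2,2]$ modulo $P$. The eigenvalues are then given by the zeros of the Fredholm determinant of
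\[
\varphi(z)+\int_{-2}^2\mathsf G(z-z')\frac{U''(z')\varphi(z')}{U(z')-c}\,\dd z'=0,\qquad\mathsf G(z)=\frac12\sum_{j\in\mathbb Z}\e^{-|z+jP|+i\mu jP}.
\]
Consider $P=\infty$ and the classical triangular jet $U=(1-|z|)_+$, see \cite{DR}. The equation is then a $3\times3$ system. It has a nonzero even solution when $2c^2-(1+\e^{-2})c+2\e^{-2}=0$, and the roots are not real because $1+\e^{-2}<4/\e$. Choose $\sigma>0$ so that the determinant has a zero in $\{\im c>\sigma\}$ and none on $\{\im c=\sigma\}$.

Now mollify the jet and let $P\to\infty$. The profiles and the kernels converge uniformly, and the measures $U''$ converge weakly with bounded mass. By the Fredholm series and Hadamard's inequality, the determinants converge uniformly in $\mu$ and in $\im c\geq\sigma$; they tend to $1$ as $c\to\infty$. Rouch\'e's theorem gives the required property for a smooth periodic profile. We rescale the period to $2\pi$ and subtract the mean, which only shifts $c$ by a real number. The property is stable under perturbations of $\cR$ that are small in norm. So we may vary $\alpha$, and approximate $U$ in $C^2$ by a trigonometric polynomial.
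\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:inst}]
The equation $(1+t^2)\ddot\wa+\beta^2\wa=0$ has a regular singular point at infinity. We take the solution
\[
\wa=\eps\re\Big(t^{\frac12+\sqrt{\frac14-\beta^2}}\big(1+O(t^{-2})\big)\Big),
\]
for which $|\wa|+\jap t|\wb|\lesssim\eps\jap t^{1-\gamma_\beta}$. After increasing $T$ by a bounded factor, we may assume that $a_0:=\wa(T)\approx\eps T^{1-\gamma_\beta}$. Both $a_0$ and $T$ are large if $K$ is. Let $\eta=\alpha_0(1+T^2)$ and $T'=(1+\delta_1)T$, with $\delta_1>0$ small and fixed. On $[T,T']$ we have $\wa\approx a_0$, $T|\wb|\lesssim a_0$, $\mu\approx T$, $|\dot\alpha|+|\dot\mu|\lesssim1$, and Lemma \ref{lem:Ray} applies.

\bullpar{Growth on $[T,T']$}
Let $P_\pm$ be the spectral projections of $\cR$ to the right and to the left of $\{\re=\sigma\}$, and define the Hermitian form
\[
Q(\omega)=\int_0^\infty\Big(\norm{\e^{-\tau(\cR-\sigma)}P_+\omega}^2-\norm{\e^{\tau(\cR-\sigma)}P_-\omega}^2\Big)\dd\tau.
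\]
The form $Q$ and its derivatives in $(\alpha,\mu)$ are uniformly bounded, and
\[
2\re Q(\cR\omega,\omega)=2\sigma Q(\omega)+\norm{P_+\omega}^2+\norm{P_-\omega}^2\geq2\sigma Q(\omega)+\tfrac12\norm\omega^2.
\]
Let $|\theta|_T^2=a_0^{-1}(\norm{\de_z\theta}^2+T^2\norm\theta^2)$. The symbol of $-\Delta_L$ is $\gtrsim(T+|k|)^2$, so $|\mathcal D\Delta_L^{-1}\omega|_T\lesssim a_0^{1/2}\norm\omega$. Also $\norm{\de_z\theta}\leq a_0^{1/2}|\theta|_T$ and $[\de_z,\mathcal T]=O(a_0)$. Hence $\mathcal Q=Q(\omega)-|\theta|_T^2$ satisfies, along \eqref{eq:lin},
\[
\dot{\mathcal Q}\geq2\sigma\wa\mathcal Q+\wa\Big(\tfrac12\norm\omega^2+2\sigma|\theta|_T^2\Big)-O\big(a_0^{1/2}+a_0/T\big)\big(\norm\omega^2+|\theta|_T^2\big)\geq2\sigma\wa\mathcal Q.
\]

At time $T$, let $\omega_+$ be a unit eigenvector in the range of $P_+$, with eigenvalue $-i\alpha c$. Then $\omega_+=U''\chi_+$, where $\chi_+=(U-c)^{-1}H^{-1}\omega_+$ and $\e^{-i\lfloor\mu\rfloor z}\chi_+$ is bounded in $H^2$. Let $\chi$ be the truncation of $\chi_+$ to $|k-\mu|\leq T$. We solve \eqref{eq:lin} with
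\begin{equation}\label{eq:datum}
(\omega,\theta)(T)=(\mathcal B\chi,\mathcal D\chi).
\end{equation}
Then $Q(\omega(T))\gtrsim\eta^2a_0^2$, whereas $|\theta(T)|_T^2\lesssim\eta^2a_0$. So $\mathcal Q(T)\geq1$, and $\mathcal Q(T')\geq\e^{2\sigma_1a_0T}$ for some fixed $\sigma_1>0$. The resolvents of $\cR$ and of $-i\alpha U$ differ by an operator that gains two derivatives. Thus $P_+$ is bounded from $H^{-1}$ to $L^2$ for $\mu\in[0,1]$, and has norm $O(T)$ for $\mu\approx T$. Since $\mathcal Q\lesssim\norm{P_+\omega}^2$,
\begin{equation}\label{eq:growth}
\norm{\omega(T')}_{H^{-1}}\gtrsim T^{-1}\e^{\sigma_1a_0T}.
\end{equation}

\bullpar{Transfer to time zero}
Let $S(t)$ be the solution operator of \eqref{eq:lin} from time $0$ on $\cH=H^{-1}\times L^2$. Adjoints refer to the $L^2$ pairing, so $\cH^*=H^1\times L^2$. Consider the Poisson operator of the Boussinesq system \cite{Ben}, evaluated on the wave:
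\[
\JJ(t)=\begin{pmatrix}\mathcal B&\mathcal D\\\mathcal D&0\end{pmatrix}:\cH^*\to\cH.
\]
Multiplying the matrices and using \eqref{eq:wave}, we find
\[
L\JJ+\JJ L^*=\begin{pmatrix}\beta^2[\mathcal D,\de_z]&[\mathcal D,\mathcal T]\\ {}[\mathcal D,\mathcal T]&0\end{pmatrix}=\begin{pmatrix}-i\beta^2\eta\wb U''&i\alpha\wa U'\\ i\alpha\wa U'&0\end{pmatrix}=\dot\JJ.
\]
Hence $\JJ(t)=S(t)\JJ(0)S(t)^*$. The datum \eqref{eq:datum} equals $\JJ(T)(\chi,0)$, so
\begin{equation}\label{eq:sympl}
(\omega,\theta)(T')=S(T')\JJ(0)S(T)^*(\chi,0).
\end{equation}

It remains to localize in $k$. For $0\leq t\leq T'$, the symbol of $-\Delta_L$ is $\gtrsim\max\{\jap k^2,\eta^2/\jap t^2\}$. Therefore
\[
\norm L_{\cH\to\cH}\lesssim1+(1+\alpha)|\wa|+\jap t|\wb|,
\]
and the right-hand side has integral $O(\eta)$ over $[0,T']$. The same holds for $\e^{-|k|}L\e^{|k|}$, because $U$ is a trigonometric polynomial. Thus $S(T')$ and $\e^{|k|}S(T)^*(\chi,0)$ have norms at most $\e^{O(\eta)}$. For $K_1$ large, the frequencies $|k|>K_1\eta$ of $S(T)^*(\chi,0)$ then contribute $O(1)$ to \eqref{eq:sympl}. The operator $\JJ(0)$ has norm $O(\eta)$ and shifts $k$ by a bounded amount. Let $\Sigma$ be the larger of the norms of $S(T)$ and $S(T')$ restricted to $|k|\leq2K_1\eta$. By \eqref{eq:growth} and \eqref{eq:sympl},
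\[
\e^{\sigma_1a_0T}\lesssim T^C(1+\Sigma^2).
\]
The norm of $\cH$ is equivalent to the $L^2$ norm of $(u,\theta)$ up to powers of $T$, and $a_0T\approx\eps T^{2-\gamma_\beta}\geq KT$. The theorem follows for $K$ large.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BBCZD} J. Bedrossian, R. Bianchini, M. Coti Zelati and M. Dolce, \emph{Nonlinear inviscid damping and shear-buoyancy instability in the two-dimensional Boussinesq equations}, Comm. Pure Appl. Math. 76 (2023); arXiv:2103.13713.

\bibitem{BGM} J. Bedrossian, P. Germain and N. Masmoudi, \emph{On the stability threshold for the 3D Couette flow in Sobolev regularity}, Ann. of Math. 185 (2017).

\bibitem{BM} J. Bedrossian and N. Masmoudi, \emph{Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations}, Publ. Math. IH\'ES 122 (2015).

\bibitem{Ben} T. B. Benjamin, \emph{On the Boussinesq model for two-dimensional wave motions in heterogeneous fluids}, J. Fluid Mech. 165 (1986).

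\bibitem{BCZD} R. Bianchini, M. Coti Zelati and M. Dolce, \emph{Linear inviscid damping for shear flows near Couette in the 2D stably stratified regime}, Indiana Univ. Math. J. 71 (2022).

\bibitem{CN} D. Chae and H.-S. Nam, \emph{Local existence and blow-up criterion for the Boussinesq equations}, Proc. Roy. Soc. Edinburgh Sect. A 127 (1997).

\bibitem{CZN} M. Coti Zelati and M. Nualart, \emph{Explicit solutions and linear inviscid damping in the Euler--Boussinesq equation near a stratified Couette flow in the periodic strip}, arXiv:2309.08419.

\bibitem{DM} Y. Deng and N. Masmoudi, \emph{Long-time instability of the Couette flow in low Gevrey spaces}, Comm. Pure Appl. Math. 76 (2023).

\bibitem{DZ} Y. Deng and C. Zillinger, \emph{Echo chains as a linear mechanism: norm inflation, modified exponents and asymptotics}, arXiv:1910.12914.

\bibitem{DR} P. G. Drazin and W. H. Reid, \emph{Hydrodynamic Stability}, Cambridge University Press, 1981.

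\bibitem{EN} A. Enciso and M. Nualart, \emph{Linear inviscid damping for stably stratified Boussinesq flows}, arXiv:2510.27278.

\bibitem{FR} E. Frieman and M. Rotenberg, \emph{On hydromagnetic stability of stationary equilibria}, Rev. Modern Phys. 32 (1960).

\bibitem{GNR} E. Grenier, T. T. Nguyen and I. Rodnianski, \emph{Landau damping for analytic and Gevrey data}, Math. Res. Lett. 28 (2021).

\bibitem{Har} R. J. Hartman, \emph{Wave propagation in a stratified shear flow}, J. Fluid Mech. 71 (1975).

\bibitem{How} L. N. Howard, \emph{Note on a paper of John W. Miles}, J. Fluid Mech. 10 (1961).

\bibitem{IJ} A. D. Ionescu and H. Jia, \emph{Non-linear inviscid damping near monotonic shear flows}, Acta Math. 230 (2023).

\bibitem{MSZ} N. Masmoudi, B. Said-Houari and W. Zhao, \emph{Stability of Couette flow for 2D Boussinesq system without thermal diffusivity}, arXiv:2010.01612.

\bibitem{MZ} N. Masmoudi and W. Zhao, \emph{Nonlinear inviscid damping for a class of monotone shear flows in a finite channel}, Ann. of Math. 199 (2024).

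\bibitem{Mil} J. W. Miles, \emph{On the stability of heterogeneous shear flows}, J. Fluid Mech. 10 (1961).

\bibitem{MV} C. Mouhot and C. Villani, \emph{On Landau damping}, Acta Math. 207 (2011).

\bibitem{YL} J. Yang and Z. Lin, \emph{Linear inviscid damping for Couette flow in stratified fluid}, J. Math. Fluid Mech. 20 (2018).

\bibitem{ZZ} C. Zhai and W. Zhao, \emph{Stability threshold of the Couette flow for Navier--Stokes Boussinesq system with large Richardson number $\gamma^2>\frac14$}, arXiv:2204.09662.

\bibitem{Zil} C. Zillinger, \emph{On stability estimates for the inviscid Boussinesq equations}, arXiv:2209.01950.

\end{thebibliography}

\end{document}
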